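# The Riemann–Hilbert problem for holomorphic $\mathfrak{sl}_2$-systems, and Schwarzian equations with prescribed exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all representations of a closed surface group in $\mathrm{SL}_2(\mathbb C)$ that are monodromies of holomorphic connections on the trivial bundle over some compact Riemann surface. This answers a question of Ghys. Every non-elementary representation occurs, so every compact quotient of $\mathrm{SL}_2(\mathbb C)$ contains holomorphic curves of every geometric genus $g\ge2$. The same method realizes non-elementary representations of punctured surface groups, in every genus $g\ge 2$ and in most genus one cases, by Schwarzian equations with arbitrary compatible exponents.

## 1. Introduction

Which representations of a surface group are monodromies of linear differential equations of order two, when the complex structure may vary? We study this question for first order systems and for scalar (Schwarzian) equations.

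Let $S=S_{g,k}$ be an oriented surface of genus $g$ with $k$ punctures, where $2g-2+k>0$. Let $\pi=\pi_1(S)$, with peripheral loops $c_1,\dots,c_k$. A representation is *non-elementary* if it is not unitarizable and preserves no point or pair of points of $\mathbb P^1$. All Riemann surfaces are marked by $S$. Realizability is therefore invariant under the pure mapping class group.

### 1.1 Holomorphic systems

Let $k=0$. A *holomorphic system* is a compact Riemann surface $X$ with an equation
$$dY+\Omega Y=0,\qquad \Omega\in\mathfrak{sl}_2(\mathbb C)\otimes H^0(X,K_X).$$
A representation $\rho$ is the monodromy of a system on $X$ exactly when there is a holomorphic map $F:\widetilde X\to \mathrm{SL}_2(\mathbb C)$ with $F(\gamma x)=\rho(\gamma)F(x)$. In that case $\Omega=F^{-1}dF$.

Ghys asked which $\rho$ occur; see [Gh, CDHL] and the problem stated in [BDHH1]. The following was known.

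- On irreducible systems the monodromy map is a local isomorphism in genus two [CDHL], and generically so in every genus [BD].
- Some Fuchsian representations occur [BDHH1], as do some representations into particular cocompact lattices [BDHH2].
- The strongest result is due to Lin and Marković [LM]. Every *discrete faithful* representation occurs, on a dense set of curves in moduli space. It follows that every compact quotient of $\mathrm{SL}_2(\mathbb C)$ contains curves of large genus.

We give the complete answer.

**Theorem A.** *Let $g\ge2$. A representation $\rho:\pi_1(S_{g,0})\to\mathrm{SL}_2(\mathbb C)$ is the monodromy of a holomorphic system if and only if one of the following holds.*

1. *$\rho$ is non-elementary.*
2. *$\rho$ is conjugate to $\begin{pmatrix}\chi&*\\0&\chi^{-1}\end{pmatrix}$ with $|\chi|\not\equiv1$.*
3. *$\rho$ is conjugate to $\begin{pmatrix}1&p\\0&1\end{pmatrix}$, where $p:\pi\to\mathbb C$ is zero or satisfies Haupt's conditions: the number $\sum_i\operatorname{Im}\big(\overline{p(a_i)}\,p(b_i)\big)$, computed in a symplectic basis, is positive, and it exceeds the covolume of $p(\pi)$ if $p(\pi)$ is a lattice.*

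*In case 1, the curves carrying a system with monodromy $\rho$ for which $\det\Omega$ has simple zeros are dense in the moduli space $\mathcal M_g$.*

Case 3 is Haupt's theorem [Ha]. The new existence statements are cases 1 and 2.

**Corollary B.** *Let $\Gamma\subset \mathrm{SL}_2(\mathbb C)$ be a cocompact lattice, $M=\Gamma\backslash\mathrm{SL}_2(\mathbb C)$, and $g\ge2$.*

1. *A continuous map $S_{g,0}\to M$ is homotopic to a nonconstant holomorphic map, for some complex structure, if and only if the image of $\pi$ in $\Gamma$ is non-elementary or infinite abelian.*
2. *$M$ contains infinitely many pairwise non-isomorphic immersed compact curves of geometric genus $g$.*

### 1.2 Schwarzian equations

A *Schwarzian equation* is locally $y''=Qy$, where $y$ is a section of $K_X^{-1/2}$ and $-2Q$ is a projective connection, holomorphic away from the punctures. It has *exponent* $\pm\theta\in\mathbb C$ at a puncture if
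$$Q=\frac{\theta^2-1}{4z^2}+O(1/z).$$
For example, a cone point of angle $2\pi\theta$ has exponent $\theta$, and a cusp has exponent $0$. A puncture is *apparent* if its projective monodromy is trivial.

Gallo, Kapovich and Marden [GKM] determined the monodromies on closed surfaces, and Le Fils [LF2] did so with prescribed branch orders. For punctured surfaces, Gupta [Gu] and Faraco–Gupta [FG] determined the monodromies when the exponents are not prescribed. The monodromy fixes the exponents only up to sign and integers. Faraco and Gupta point out that prescribing cone angles as well is more delicate, and Nascimento [Na] asks for the minimal exponents.

The local solutions $z^{(1\pm\theta)/2}(1+\cdots)$ give necessary conditions. Call $(\theta_1,\dots,\theta_k)$ *compatible* with $\bar\rho:\pi\to\mathrm{PSL}_2(\mathbb C)$ if

- $\bar\rho$ has a lift $\rho$ to $\mathrm{SL}_2(\mathbb C)$ with $\operatorname{tr}\rho(c_j)=-2\cos\pi\theta_j$ for all $j$, and
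- $\theta_j\neq0$ whenever $\bar\rho(c_j)=1$ (exponent $0$ always produces a logarithm).

Apart from local conditions, this is at most one parity condition.

**Theorem C.** *Let $g\ge1$, and let $\bar\rho:\pi_1(S_{g,k})\to\mathrm{PSL}_2(\mathbb C)$ be non-elementary, with $k'\geq 1$ non-apparent punctures. Assume $(g,k')\ne(1,2)$. Then $\bar\rho$ is the monodromy of a Schwarzian equation with exponents $\theta_1,\dots,\theta_k$ if and only if these are compatible with $\bar\rho$. In that case the pointed curves carrying such an equation are dense in $\mathcal M_{g,k}$.*

For $k'=0$, existence is known [GKM, LF2]. For closed unbranched structures, density is due to Baba and Gupta [BG]. Theorem C does not address elementary representations, genus zero, or $(g,k')=(1,2)$.

### 1.3 Method

As in [LM], we use mapping classes to move $\rho$ into a region governed by WKB asymptotics. Our implementation uses neither Higgs bundles nor compactifications.

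We choose a pants decomposition adapted to $\rho$, by twisting in the manner of [GKM]. We then consider equations with a large parameter $t$, whose leading term is close to a Jenkins–Strebel differential for this decomposition. (Compare [HN] for the link between such differentials and Fenchel–Nielsen coordinates.) Half of the parameters are used to match the cuff traces of $\rho$ exactly. The other half move the complex twist parameters over a ball of radius comparable to $t$. The twist parameters of the Dehn twists of $\rho$ form a lattice, and a large ball must meet it.

The reducible case needs a separate degeneration argument, given in §5.

## 2. Good pants decompositions

A matrix in $\mathrm{SL}_2(\mathbb C)$ is *loxodromic* if its trace is not in $[-2,2]$. A pants decomposition of $S$ is *good* for $\rho:\pi\to\mathrm{SL}_2(\mathbb C)$ if every cuff (interior curve) has loxodromic image and $\rho$ is irreducible on every pair of pants.

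**Proposition 2.1.** *Let $g\ge1$, and let $\rho$ be non-elementary with all $\rho(c_j)\neq\pm I$. If $(g,k)=(1,2)$, assume $\operatorname{tr}\rho(c_1)+\operatorname{tr}\rho(c_2)\ne0$. Then $\rho$ has a good pants decomposition.*

For closed surfaces this is contained in [GKM], as corrected in [LF1]. We give a proof that allows punctures. We use three elementary facts.

**(F1)** Matrices $U,V$ have a common fixed point in $\mathbb P^1$ if and only if the traces $x,y,z$ of $U,V,UV$ satisfy $x^2+y^2+z^2-xyz=4$. Otherwise these traces determine $(U,V)$ up to conjugacy.

**(F2)** A group containing a loxodromic $L$ is elementary if and only if it fixes one of the two fixed points of $L$ or preserves the pair.

**(F3)** If $L$ is loxodromic, then $\operatorname{tr}(L^nM)=M_{11}\lambda^n+M_{22}\lambda^{-n}$ in an eigenbasis of $L$. The matrix $M$ swaps the fixed points of $L$ if and only if $\operatorname{tr}M=\operatorname{tr}LM=0$. If it does not, then $\operatorname{tr}(L^nM)$ vanishes for at most one $n$, and tends to infinity as $n\to+\infty$ or as $n\to-\infty$.

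Standard generators of $\pi$ satisfy $\prod[a_i,b_i]\prod c_j=1$, where $[a,b]=aba^{-1}b^{-1}$. A *handle* is the pair $(a,b)=(a_1,b_1)$ in some standard generating set. Capital letters denote images under $\rho$. The moves $(a,b)\mapsto(ab^j,b)$ and $(a,b)\mapsto(a,ba^l)$ preserve $[a,b]$.

Call a simple loop $c$ outside the handle *adjacent* if $c$ and $[a,b]c$ bound a two-holed torus containing the handle. Adjacent loops, together with $a$ and $b$, generate $\pi$. Put $e=b^{-1}c$. The identities
$$[a,b]c=(aca^{-1})[a,e^{-1}],\qquad c[a,b]=[ca,b](bcb^{-1})$$
exhibit $\langle a,e\rangle$ and $\langle ca,b\rangle$ as handle groups, up to conjugacy.

If $(c,d)=(a_2,b_2)$, the powers of the Dehn twist along $e$ are
$$a\mapsto ae^{-n},\quad b\mapsto e^nbe^{-n},\quad c\mapsto e^nce^{-n},\quad d\mapsto de^{-n}.\tag{2.1}$$
If $g=1$ and $c=c_1\cdots c_j$, they act in the same way on $a,b$ and conjugate each of $c_1,\dots,c_j$ by $e^n$. In both cases the other generators are fixed.

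*Proof of Proposition 2.1.*

**Step 1: nonseparating simple curves have unbounded traces.** By [BGMW, Theorem C], in positive genus a semisimple representation with bounded mapping class group orbit in the character variety is unitary or dihedral. Finitely many traces of simple curves generate the coordinate ring of that variety [BGMW, §2]. So $\rho$ has unbounded traces on simple curves.

Every separating simple curve is a boundary curve of an embedded two-holed torus. In such a torus put $x=ab$, $y=a^{-1}$, $z=b^{-1}c$. The boundary curves are $xyz$ and $yxz$, while $x,y,z,xy,yz,xz$ are simple and nonseparating. By Fricke's identity, the traces of $xyz$ and $yxz$ are the roots of a monic quadratic whose coefficients are polynomials in those six traces. A bound on nonseparating curves would therefore bound all simple curves.

**Step 2: there is a non-elementary handle.** Choose a handle with $B$ loxodromic. The elements $b$, $a$ and $ca$, for $c$ adjacent, generate $\pi$. After replacing $a$ by some $ca$, we may thus assume that $A$ does not preserve the pair of fixed points of $B$.

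Suppose $\langle A,B\rangle$ is elementary. Then $A$ fixes exactly one of these points, say $\infty$. Choose an adjacent $c$ such that $M=B^{-1}C$ does not fix $\infty$. For large $j$ the matrices $AB^j$ are loxodromic, with fixed points $\infty$ and $p_j$, and the $p_j$ are pairwise distinct. Choose $j$ with $Mp_j\ne p_j$ and $M\infty\ne p_j$. By (F2), the handle group $\langle AB^j,M\rangle$ is non-elementary.

**Step 3: normalizing the handle.** Fix a non-elementary handle, so that $\kappa=\operatorname{tr}[A,B]\ne2$. Cutting it along $b$ gives a pair of pants with traces $(x,x,\kappa)$, where $x=\operatorname{tr}B$. By (F1) this is reducible only if $(\kappa-2)(\kappa+2-x^2)=0$.

Hence, if $|\operatorname{tr}B|$ is large, $B$ and $ABA^{-1}$ have no common fixed point. Equivalently, $A$ has no zero entry in an eigenbasis of $B$. The same statement holds with $A$ and $B$ exchanged.

By Step 1, applied to the handle, we may choose its generators with $|\operatorname{tr}B|$ this large. This proves the proposition for $(g,k)=(1,1)$. It also gives $|\operatorname{tr}AB^j|\to\infty$ as $j\to\infty$.

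Call $C\in\mathrm{SL}_2(\mathbb C)$ *exceptional* if $M=B^{-1}C$ satisfies
$$\operatorname{tr}M=\operatorname{tr}MA=\operatorname{tr}MAB=0.\tag{2.2}$$
The matrices $I,A,AB,B$ form a basis of $M_2(\mathbb C)$. So an exceptional $C$ is unique up to sign, and $\operatorname{tr}C=\operatorname{tr}MB\ne0$. Also $C\neq\pm I$, since $\operatorname{tr}B\neq0$. Finally, (2.2) gives $AM=MA^{-1}$. Using $A^{-1}=(\operatorname{tr}A)I-A$, we get
$$\operatorname{tr}([A,B]C)=\operatorname{tr}(ABA^{-1}M)=-\operatorname{tr}(ABMA^{-1})=-\operatorname{tr}C.\tag{2.3}$$

**Step 4: choosing a twisting curve.**

*Claim.* Let $c$ be adjacent with $C$ non-exceptional. Let $\Sigma\subset\mathbb P^1$ be finite. Let $D\in \mathrm{SL}_2(\mathbb C)$ be such that $\operatorname{tr}D\neq0$ or $CD$ is non-exceptional. Then, after moves within the handle:

- $B$ and $E=B^{-1}C$ are loxodromic;
- $E$ fixes no point of $\Sigma$;
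- $D$ does not swap the fixed points of $E$.

To prove this, put $A_j=AB^j$. Two distinct powers of $B$ span the same space as $I$ and $B$. So a matrix that swaps the fixed points of $A_j$ for two large values of $j$ satisfies (2.2). Also, no point is fixed by two of the $A_j$, since it would be fixed by $A$ and $B$.

Thus we can fix $j$ such that $A_j$ has large trace, fixes no point of $\Sigma$, and does not have its fixed points swapped by $B^{-1}C$. If $\operatorname{tr}D=0$, we also require that they are not swapped by $B^{-1}CD$.

Replace $(a,b)$ by $(ab^j,b(ab^j)^l)$. The new $B$ is $BA_j^l$, which is loxodromic for large $|l|$ by Step 3. The new $E$ is $A_j^{-l}B^{-1}C$. By (F3) it is loxodromic for all large $l$ of one sign, and if $\operatorname{tr}D=0$ then $\operatorname{tr}ED=0$ for at most one $l$. A point fixed by $E$ for two values of $l$ is fixed by $A_j$, so it is not in $\Sigma$. This proves the claim.

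After the twist (2.1), the handle group is conjugate to $\langle E^{-n}A,B\rangle$. *This group is non-elementary for all but finitely many $n$.* Indeed, let $p,p'$ be fixed points of $B$, possibly equal. If $E^{-n}Ap=p'$ for two values of $n$, then $E$ fixes $p'$, so $Ap=p'$. Now apply (F2) and the fact that $\langle A,B\rangle$ is non-elementary.

**Step 5: induction on $3g-3+k$.**

*Suppose $g\ge2$*, and put $(c,d)=(a_2,b_2)$. If $C$ is exceptional, then $D$ or $DC$ is noncentral. Replacing $d$ by $dc$ if necessary, and then $c$ by $cd$, makes $C$ non-exceptional. If now $CD$ is exceptional, replace $d$ by $dc$, which has nonzero trace.

The claim now applies. For a suitable $n$, the twist (2.1) makes $d$ loxodromic and keeps the first handle non-elementary. Cut along $d$. The resulting surface, of type $(g-1,k+2)$, satisfies the hypotheses of the proposition: if its type is $(1,2)$, its two boundary traces are equal and nonzero.

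*Suppose $g=1$ and $k\ge2$.* If $C_1$ is non-exceptional, put $j=1$. Otherwise $k\ge3$, by (2.3) and our hypothesis. Then $C_1C_2\ne\pm C_1$ is non-exceptional, and we put $j=2$.

Apply the claim with $c=c_1\cdots c_j$, with $D=I$, and with $\Sigma$ the set of fixed points of $C_j$ and $C_{j+1}$. Both matrices then have nonzero off-diagonal entries in an eigenbasis of $E$. Hence
$$|\operatorname{tr}(E^nC_jE^{-n}C_{j+1})|\to\infty.$$
After a high twist, the curve $c_jc_{j+1}$ is therefore loxodromic, and by (F1) it cuts off an irreducible pair of pants. The remaining surface has type $(1,k-1)$ and contains a non-elementary handle. Its new boundary trace is arbitrarily large, so it satisfies the hypotheses. ∎

## 3. A realization theorem

Let $g\ge1$ and $n=3g-3+k$. Let $\mathcal Q$ be the space of marked pairs $(X_q,q)$, where $q$ is a quadratic differential with simple poles at the punctures and simple zeros. For $(g,k)=(1,1)$ we take instead the nonzero holomorphic differentials. The space $\mathcal Q$ has dimension $2n$. It is open and dense in the bundle of integrable quadratic differentials over Teichmüller space.

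Let $U\subset\mathcal Q$ be a nonempty open set over which the curves $X_q$ are smoothly identified with $S$. A *WKB family* over $U$ is a family of flat $\mathrm{SL}_2(\mathbb C)$-bundles $\mathcal E_{q,t}$ on $S$, for $q\in U$ and real $t\ge t_0$, with two properties.

**(W1)** For each $t$, the monodromy representation can locally be chosen holomorphic in $q$.

**(W2)** Off a fixed finite subset of $S$, in a smooth trivialization, the horizontal sections satisfy
$$dY=(t\Phi_q+\Psi_{q,1/t})Y.$$
Here $\Phi$ and $\Psi$ are $\mathfrak{sl}_2$-valued 1-forms, jointly smooth in the point of $S$, in $q$, and in $1/t\in[0,1/t_0]$. The form $\Phi_q$ has type $(1,0)$ on $X_q$, and $-\det\Phi_q=q$.

**Theorem 3.1.** *Suppose that $\rho$ has a good pants decomposition, and that all members of a WKB family have the same peripheral traces as $\rho$. Then for arbitrarily large $t$ there are $q\in U$ and a pure mapping class $\phi$ such that $\mathcal E_{q,t}$ has monodromy $\rho\circ\phi$.*

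We need only the classical WKB estimate away from turning points.

**Lemma 3.2.** *Consider $Y'=(t\Phi(s)+\Psi(s))Y$ on $[0,1]$, with $\Psi$ traceless and $\Phi=G\operatorname{diag}(\mu,-\mu)G^{-1}$, $\det G=1$. Assume that $G,\mu,1/\mu,\Psi$ are bounded in $C^2$ uniformly in $t$, and that $\operatorname{Re}\mu\ge-C/t$. Put*
$$H=G^{-1}\Psi G-G^{-1}G',\qquad m(s)=\int_0^s(t\mu+H_{11}).$$
*Then the transport $T(s)$ from $0$ to $s$ satisfies, uniformly,*
$$G(s)^{-1}T(s)G(0)=\operatorname{diag}(e^{m(s)},e^{-m(s)})+O(t^{-1}e^{\operatorname{Re}m(s)}).$$

*Proof.* Choose an off-diagonal $N$ such that $H+[\operatorname{diag}(\mu,-\mu),N]$ is diagonal. It is bounded in $C^1$. The substitution $Y=e^mG(I+N/t)Y_1$ gives
$$Y_1'=\big(\operatorname{diag}(0,-2m')+O(1/t)\big)Y_1.$$
Since $\operatorname{Re}m'$ is bounded below, the diagonal equation has bounded forward transport. By Duhamel's formula and Gronwall's inequality, the transport for $Y_1$ is $\operatorname{diag}(1,e^{-2m})+O(1/t)$. ∎

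*Proof of Theorem 3.1.*

**Step 1: a Jenkins–Strebel differential.** On a fixed curve, taking the vertical foliation is a homeomorphism from integrable quadratic differentials to measured foliations [HM, Ga]. The pure mapping class group acts minimally on projective measured foliations; the usual proof [FLP] uses only Dehn twists.

So $U$ contains a differential $q^0$ whose vertical foliation is a positively weighted image of the good decomposition under a pure mapping class. Changing $\rho$ by that class, we may assume that $q^0$ consists of $n$ vertical cylinders whose cores $\gamma_1,\dots,\gamma_n$ form a good decomposition for $\rho$.

On the $i$th cylinder choose a branch $\omega_i$ of $\sqrt q$. Put $Z_i=\int_{\gamma_i}\omega_i$. Let $W_i$ be the integral of $\omega_i$ along a segment crossing the cylinder between singular points on its two boundaries, directed so that $\operatorname{Re}W_i>0$.

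On the canonical double cover, the cores and segments give anti-invariant cycles with $\hat\gamma_i\cdot\hat\gamma_j=0$ and $\hat\gamma_i\cdot\hat s_j=\pm2\delta_{ij}$. They therefore form a basis of the $2n$-dimensional anti-invariant homology. Hence $(Z,W)$ are holomorphic period coordinates near $q^0=(Z^0,W^0)$ [Ve]. For type $(1,1)$ they are simply the two lattice periods.

The $Z_i^0$ are purely imaginary. Varying $W$ with $Z=Z^0$ changes only the twists of the cylinders and their widths $\operatorname{Re}W_i$.

On this slice, choose the cores $\gamma_i$ to be closed vertical trajectories, and cut along them into pants. Each core has two *sides* $\sigma,\sigma'$, each a boundary of a pair of pants. Let $w_\sigma$ be the width of the part of the cylinder on side $\sigma$, so that
$$w_\sigma+w_{\sigma'}=\operatorname{Re}W_i.$$
For each edge of the vertical critical graph, choose a horizontal arc that crosses the edge once and ends on the cores on either side of it. Choose all cores and arcs to vary smoothly with $W$ and to avoid the finite set in (W2).

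**Step 2: matching the cuff traces.** Let $t\to\infty$ along a sequence for which all $e^{tZ_i^0}$ converge. Put
$$q=(Z^0+\zeta/t,\;W),$$
with $\zeta$ bounded, and use the cores and arcs belonging to $(Z^0,W)$.

Along a core, $\mu=\omega_i(\gamma_i')$ is bounded away from zero and has real part $O(1/t)$. Apply Lemma 3.2 with a periodic eigenframe $G$ that is smooth in the parameters. Since $\int t\mu=tZ_i^0+\zeta_i$, the monodromy of $\gamma_i$ in this frame converges locally uniformly to
$$\operatorname{diag}\big(e^{\zeta_i+k_i(W)},\,e^{-\zeta_i-k_i(W)}\big)\tag{3.1}$$
for some continuous function $k_i$. The cuff traces are holomorphic in $(\zeta,W)$ by (W1), and they converge to $2\cosh(\zeta_i+k_i(W))$.

Let $\lambda_i$ be the eigenvalue of $\rho(\gamma_i)$ with $|\lambda_i|>1$. Choose $\zeta^0$ with $e^{\zeta_i^0+k_i(W^0)}=\lambda_i$. At $(\zeta^0,W^0)$, the $\zeta$-Jacobian of the limiting traces is $\operatorname{diag}(\lambda_i-\lambda_i^{-1})$, which is invertible.

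The holomorphic implicit function theorem is stable under locally uniform convergence. So there are a fixed small ball $\mathbb B$ about $W^0$ and, for large $t$, holomorphic maps $\zeta_t:\mathbb B\to\mathbb C^n$ with values near $\zeta^0$, such that
$$\mathcal E=\mathcal E_{(Z^0+\zeta_t(W)/t,\,W),\,t}$$
has *exactly* the same cuff traces as $\rho$. After shrinking $\mathbb B$, all estimates below are uniform on it.

**Step 3: twist parameters.** Let $\mathcal V$ be the flat bundle of $\rho$, with a fixed Hermitian metric. On each pair of pants $P$, the bundles $\mathcal V$ and $\mathcal E$ have the same three boundary traces. By (F1) there is a flat isomorphism
$$h_P:\mathcal V|_P\to\mathcal E|_P$$
of determinant one, unique up to sign. The intertwiners form the one-dimensional kernel of a holomorphic family of linear maps. So we can choose $h_P$ holomorphic in $W\in\mathbb B$.

Give $\mathcal E$ the norm coming from the trivialization in (W2). Along a core, $\mathcal E$ splits into the two eigenlines of the monodromy. By (3.1) and Lemma 3.2, these converge uniformly to the eigenlines of $\Phi$. Moreover, transport along any subarc of the core is bounded, as is its inverse.

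For a side $\sigma\subset\partial P$, call the two lines $\mathcal E_\sigma^{\rm in}$ and $\mathcal E_\sigma^{\rm out}$. The line $\mathcal E_\sigma^{\rm in}$ is the one whose limiting $\Phi$-eigenvalue is positive on the horizontal direction pointing into $P$. For opposite sides of a core,
$$\mathcal E_\sigma^{\rm out}=\mathcal E_{\sigma'}^{\rm in}.$$
Let $\mathcal V_\sigma^{\rm in},\mathcal V_\sigma^{\rm out}$ be the eigenlines of $\mathcal V$ with the same monodromy eigenvalues. By (3.1), this labelling does not depend on $t$ or $W$.

Let $\sigma\subset\partial P$ and $\sigma'\subset\partial P'$ be the sides of $\gamma_i$; we allow $P=P'$. Then $(h_{P'}|_{\sigma'})^{-1}h_P|_\sigma$ is a flat automorphism of $\mathcal V|_{\gamma_i}$ of determinant one. Write $e^{\tau_i}$ for its eigenvalue on $\mathcal V_\sigma^{\rm out}$. This defines a holomorphic map $\tau=\tau_t:\mathbb B\to\mathbb C^n$.

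The bundle $\mathcal E$ is obtained by cutting $\mathcal V$ along the cores and regluing by these automorphisms. Regluing by a power of the monodromy of $\gamma_i$ amounts to a power of the Dehn twist about $\gamma_i$. It therefore suffices to find $W$ with
$$\tau_t(W)\in\Lambda:=\prod_{i=1}^n\big(\mathbb Z\log\lambda_i+2\pi\sqrt{-1}\,\mathbb Z\big).\tag{3.2}$$
Since $|\lambda_i|>1$, the group $\Lambda$ is a cocompact lattice in $\mathbb C^n$.

**Step 4: the size of the twists.** Let $y_\sigma$ be the logarithm of the norm of $h_P$ on $\mathcal V_\sigma^{\rm out}$. Up to $O(1)$, it does not depend on the point of the core where it is measured. The eigenlines are uniformly transverse and $\det h_P=1$. So the logarithm of the norm of $h_P$ on $\mathcal V_\sigma^{\rm in}$ is $-y_\sigma+O(1)$.

Take one of the horizontal arcs, running in $P$ from a side $\sigma_1$ to a side $\sigma_2$, possibly the same. Consider the component $\mathcal E_{\sigma_1}^{\rm in}\to\mathcal E_{\sigma_2}^{\rm out}$ of the transport along it. By Lemma 3.2 and the convergence of the eigenlines, this component is nonzero, and the logarithm of its norm is $t(w_{\sigma_1}+w_{\sigma_2})+O(1)$.

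It is conjugate under $h_P$ to the corresponding component for $\mathcal V$. The latter is therefore nonzero. It is also independent of $t$ and continuous in $W$. Comparing norms gives
$$(y_{\sigma_1}-tw_{\sigma_1})+(y_{\sigma_2}-tw_{\sigma_2})=O(1).\tag{3.3}$$

Each side faces some vertex of the critical graph. Unless $(g,k)=(1,1)$, every vertex has valence $1$ or $3$. The alternating sum of (3.3) around such a vertex gives $y_\sigma=tw_\sigma+O(1)$. Hence
$$\operatorname{Re}\tau_i=y_\sigma+y_{\sigma'}+O(1)=t\operatorname{Re}W_i+O(1).\tag{3.4}$$
For type $(1,1)$ the critical graph is a circle, and (3.3) gives (3.4) directly.

**Step 5: hitting the lattice.** By (3.4), the holomorphic map $r_t(W)=\tau_t(W)-tW$ has bounded real part. Choose the logarithms $\tau_i$ so that $r_t(W^0)$ is bounded. By the Borel–Carathéodory inequality, $r_t$ is uniformly bounded on a smaller closed ball $\mathbb B'$ about $W^0$.

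Choose $v_t\in\Lambda$ at bounded distance from $tW^0$. For large $t$, the map
$$W\mapsto (v_t-r_t(W))/t$$
sends $\mathbb B'$ into itself. By Brouwer's theorem it has a fixed point, at which $\tau_t(W)=v_t$. This proves (3.2). ∎

## 4. Theorem A: non-elementary representations

For $\Omega=\begin{pmatrix}\alpha&\beta\\\gamma&-\alpha\end{pmatrix}$ we have $-\det\Omega=\alpha^2+\beta\gamma$. The image of the differential of this map is $\alpha H^0(K)+\beta H^0(K)+\gamma H^0(K)$. The next lemma is known (see [BD, LM]); we include a short proof.

**Lemma 4.1.** *If $g=2$ or $X$ is not hyperelliptic, this image equals $H^0(K^2)$ for some $\alpha,\beta,\gamma$.*

*Proof.* For $g=2$, take $\beta,\gamma$ to be a basis of $H^0(K)$.

Otherwise take $\beta$ general, with zero set $D$ consisting of $2g-2$ points. Put $V=H^0(K)|_D$, which has dimension $g-1$. By the general position theorem [ACGH, Ch. III], a nonzero element of $V$ vanishes at no more than $g-2$ points of $D$.

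Choose $\alpha$ vanishing at exactly $g-2$ points of $D$, and $\gamma$ vanishing at none. Then $\alpha V$ and $\gamma V$ both have dimension $g-1$. If $\gamma v\in\alpha V$, then $v$ vanishes at the zeros of $\alpha$ in $D$, so $v\in\mathbb C\alpha$. Thus $\alpha V+\gamma V$ has dimension at least $2g-3$. The $g$-dimensional space $\beta H^0(K)$ restricts to zero on $D$. The total dimension is therefore at least $3g-3$. ∎

Over the moduli space of curves with level three structure, $(X,\Omega)\mapsto(X,-\det\Omega)$ is a morphism of smooth irreducible varieties. By the lemma it is a submersion somewhere. The image of its submersive locus is then a nonempty Zariski open set.

Consequently every nonempty open subset of $\mathcal Q$ contains an open set $U$ with a holomorphic section $q\mapsto\Omega(q)$ satisfying $-\det\Omega(q)=q$. The connections $d+t\Omega(q)$ form a WKB family over $U$.

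By Proposition 2.1 and Theorem 3.1, every non-elementary $\rho$ is, after a change of marking, the monodromy of one of these systems. Since $U$ can be chosen inside any nonempty open subset of $\mathcal Q$, the density statement follows as well. ∎

## 5. Theorem A: elementary representations

### 5.1 Necessity, and case 3

Let $F$ be an equivariant holomorphic map for $\rho$. If $\rho$ is unitary, then $\operatorname{tr}F^*F$ descends to a subharmonic function on $X$. It is constant, so $F$ is constant and $\rho$ is trivial.

A flat line subbundle of the trivial bundle has degree zero. The corresponding map $X\to\mathbb P^1$ is therefore constant. If $\rho$ preserves a pair of lines, apply this on a cover of degree at most two. It shows that $\Omega$ is diagonal in a constant basis, so $\rho$ is reducible. Thus every elementary monodromy is reducible.

For upper triangular $\rho$, the same observation lets us take
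$$F=\begin{pmatrix}1&u\\0&1\end{pmatrix}\begin{pmatrix}e^f&0\\0&e^{-f}\end{pmatrix}.$$
Write the action of $\rho(\gamma)$ on $\mathbb C$ as $z\mapsto\chi(\gamma)^2z+\xi(\gamma)$. Equivariance says that
$$df=\alpha,\qquad du=e^{2f}\beta\tag{5.1}$$
for holomorphic 1-forms $\alpha,\beta$ on $X$, with
$$\chi(\gamma)=\exp\int_\gamma\alpha,\qquad u(\gamma x)=\chi(\gamma)^2u(x)+\xi(\gamma).$$

If $|\chi|\equiv1$, then $\operatorname{Re}f$ descends to $X$, so $\alpha=0$ and $\chi=1$. In that case $\xi$ is the period homomorphism of a holomorphic 1-form. Haupt's theorem [Ha] states that the nonzero period homomorphisms are exactly those described in case 3.

It remains to realize case 2. Fix $\chi$ with $r=\log|\chi|\ne0$. Up to conjugacy, $\rho$ is determined by the class of $\xi$ in $H^1(\pi,\mathbb C_{\chi^2})$, and only the line spanned by that class matters.

### 5.2 Choice of generators

The following lemma combines two normalizations that appear separately in [FG, §5].

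**Lemma 5.1.** *There are standard generators with $r(a_i)\ne0$ for all $i$. If $[\xi]\neq0$, we can also arrange that $\rho([a_i,b_i])\ne I$ for all $i$.*

*Proof.* The group $\mathrm{Sp}_{2g}(\mathbb Z)$ is Zariski dense in $\mathrm{Sp}_{2g}(\mathbb R)$, which is transitive on nonzero vectors. So we may assume that $r$ is nonzero on each handle. Each handle group then fixes at most one point of $\mathbb C$.

If $[\xi]\ne0$, there is no global fixed point in $\mathbb C$. Hence two consecutive handles $(a,b),(c,d)$ have no common fixed point in $\mathbb C$. By moves within them, assume $r(a),r(d)\neq0$.

The four elements $ba^l,ba^{l+1},cd^m,cd^{m+1}$ generate $\langle a,b,c,d\rangle$. For suitable $l,m$ their $r$-values are distinct and nonzero. Their fixed points in $\mathbb C$ are not all equal. We may thus assume that $B$, $C$ and $E=B^{-1}C$ are loxodromic, and that $B$ and $C$ have different fixed points in $\mathbb C$. Then $E$ fixes neither of these points.

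After the twist (2.1), the two handle groups are conjugate to $\langle E^{-n}A,B\rangle$ and $\langle C,E^{-n}D\rangle$. Each has a fixed point in $\mathbb C$ for at most one $n$. So we can make both nonabelian, keeping $r$ nonzero on each and leaving the other handles unchanged.

Any consecutive pair containing a nonabelian handle again has no common fixed point. Repeating the argument makes all handles nonabelian. Finally, replace $a_i$ by $a_ib_i$ wherever $r(a_i)=0$. ∎

Fix such generators and put $\delta_i=[a_i,b_i]$. For any cocycle $\xi$, let $z_i=\xi(a_i)/(1-\chi(a_i)^2)$ be the fixed point of $a_i$. Define
$$P_i(\xi)=\xi(\delta_i),\qquad R_i(\xi)=z_i-z_g\qquad(1\le i<g).$$
These are linear functions on $H^1(\pi,\mathbb C_{\chi^2})$.

The map $(P,R)$ is injective. Indeed, if $P=0$, then all the $\delta_i$, including $\delta_g$, act trivially, so the $i$th handle fixes $z_i$. If also $R=0$, there is a global fixed point.

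Let $T$ be the multitwist that conjugates $a_i,b_i$ by $\delta_i$ for each $i<g$. It preserves $\chi$, and $T^n$ sends $(P,R)$ to $(P,R+nP)$. We may also rescale the class. So if $[\xi]\ne0$ has coordinates $(P^0,R^0)$, it suffices to realize
$$\big(P^0/n,\;P^0+R^0/n\big)\tag{5.2}$$
for some $n\geq 1$. By Lemma 5.1, every $P_i^0$ is nonzero.

### 5.3 Plumbing tori

Choose a homomorphism $\ell:\pi\to\mathbb C$ with $e^\ell=\chi$ such that each pair $(\ell(a_i),\ell(b_i))$ is a positively oriented real basis of $\mathbb C$. This is possible because $r(a_i)\ne0$ and we may add multiples of $2\pi\sqrt{-1}$ to $\ell(b_i)$. Let $T_i$ be the torus with these periods. Choose distinct points $p_1,\dots,p_{g-1}\in T_g$.

Fix a small $\varrho>0$. For small $\varepsilon\in\mathbb C^{g-1}$, consider the necks
$$N_i=\{(x,y):xy=\varepsilon_i,\ |x+y|<\varrho\}.$$
The map $z=x+y$ is a double cover of a disc. The part of $N_i$ over $\varrho/2<|z|<\varrho$ consists of two annuli. Remove the closed discs of radius $\varrho/2$ about $p_i\in T_g$ and about $0\in T_i$. Using the coordinate $z$, glue the annulus with $|x|>|y|$ to $T_g$, and the other annulus to $T_i$.

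This gives a holomorphic family of curves $X_\varepsilon$, smooth of genus $g$ when all $\varepsilon_i\neq0$. The curve $X_0$ is nodal, with components $T_1,\dots,T_g$. The forms $dz$ glue to a holomorphic form $\alpha$, equal to $dx+dy$ on the necks.

Let $\varepsilon$ range over a product of narrow sectors. Mark $X_\varepsilon$ continuously, so that $a_i,b_i$ are the lattice loops of $T_i$ joined to a base point in $T_g$. Choose the joining paths fixed outside the necks and of bounded length in $(x,y)$ inside them. Then $\alpha$ has periods $\ell$. Taking $\beta=0$ in (5.1) settles the case $[\xi]=0$.

In a nodal family, the global sections of the dualizing sheaves form a holomorphic vector bundle. So there are forms $\beta_{\varepsilon,s}$, holomorphic in $\varepsilon$ and linear in $s\in\mathbb C^{g-1}$, such that $\beta_{0,s}$ equals $s_i\,dz$ on $T_i$ for $i<g$ and vanishes on $T_g$.

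Each neck separates the curve, so $\beta_{\varepsilon,s}$ has zero period around it. Its Laurent expansion on $N_i$ therefore reads
$$\beta_{\varepsilon,s}=\varphi_i(x)\,dx+\psi_i(y)\,dy.$$
Here $\varphi_i,\psi_i$ are holomorphic on a fixed disc and holomorphic in the parameters. At $\varepsilon=0$ we have $\varphi_i=0$ and $\psi_i=s_i$.

Define $f,u$ by (5.1), vanishing at the base point, and let $\xi_{\varepsilon,s}$ be the resulting cocycle. It depends holomorphically on $(\varepsilon,s)$. On the lift of $N_i$ reached by the joining path, $f=f_i+x+y$, where $f_i$ is independent of the parameters. Expanding the exponential and taking residues gives
$$\begin{aligned}P_i(\xi_{\varepsilon,s})&=\pm e^{2f_i}\oint e^{2x+2y}\big(\varphi_i\,dx+\psi_i\,dy\big)\\&=\pm4\pi\sqrt{-1}\,e^{2f_i}\varepsilon_i\big(\varphi_i(0)-\psi_i(0)\big)+O(\varepsilon_i^2).\end{aligned}$$

As $\varepsilon\to0$ in the sectors, the integrals across the necks converge to those on $X_0$. To see this, split each path at $|x|=|y|$ and use the expansion of $\beta$. In the limit, $u=0$ on $T_g$ and $u=\tfrac12s_i(e^{2f}-e^{2f_i})$ on $T_i$. Hence
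$$R_i(\xi_{\varepsilon,s})\to-\tfrac12e^{2f_i}s_i .$$

Now put $\varepsilon=\eta/n$. The holomorphic maps
$$G_n(\eta,s)=\big(nP(\xi_{\eta/n,s}),\,R(\xi_{\eta/n,s})\big)$$
converge locally uniformly to
$$G(\eta,s)=\big((\kappa_i\eta_is_i)_i,\,(\kappa_i's_i)_i\big),$$
where the constants $\kappa_i,\kappa'_i$ are nonzero and independent of the sectors.

Since all $P_i^0\neq0$, the equation $G=(P^0,P^0)$ has a solution $(\eta^0,s^0)$ with all coordinates nonzero. The Jacobian of $G$ is invertible there. Choose the sectors to contain $\eta^0$. For large $n$, the image of $G_n$ then contains a fixed neighbourhood of $(P^0,P^0)$. In particular it contains $(P^0,P^0+R^0/n)$. This realizes (5.2) and completes the proof of Theorem A. ∎

### 5.4 Proof of Corollary B

The group $\mathrm{SL}_2(\mathbb C)$ is 2-connected. So homotopy classes of maps $S_{g,0}\to M$ correspond to conjugacy classes of homomorphisms $\pi\to\Gamma$. Holomorphic representatives correspond to equivariant holomorphic maps $F$.

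A cocompact lattice has no nontrivial unipotent elements. Thus case 3 of Theorem A gives only constant maps, and case 2 holds exactly when the image is infinite abelian. This proves part 1.

For part 2, map $\pi$ onto a free group of rank two, and then onto a non-elementary subgroup of $\Gamma$. Theorem A gives holomorphic maps $X\to M$ for a dense set of $X\in\mathcal M_g$, with $\det\Omega$ having simple zeros. Then $\Omega$ vanishes nowhere, so these maps are immersions.

Each such $X$ is therefore an unramified cover of the normalization of its image. The curves that are unramified covers of degree greater than one lie in a proper closed subvariety of $\mathcal M_g$. By density, infinitely many of our curves avoid it. ∎

## 6. Proof of Theorem C

Necessity was explained in §1.2. For sufficiency, let $\rho$ be a lift as in the definition of compatibility.

At an apparent puncture, the exponent is, up to sign, an integer $m\ge1$, and $\rho(c_j)=(-1)^{m+1}I$. Since $k'\ge1$, there is a character $\epsilon:\pi\to\{\pm1\}$ with these signs at the apparent punctures. Then $\epsilon\rho$ descends to the surface $S'=S_{g,k'}$ obtained by filling them in. By Proposition 2.1 it has a good pants decomposition. We construct a WKB family on $S'$.

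**The equations.** Let $U$ be a small open subset of the space $\mathcal Q$ of $S'$. On the curves $X_q$, choose positions $p$ for the apparent punctures. Take them distinct, holomorphic in $q$, and away from the zeros of $q$ and from the $k'$ marked points. Near each $p$, use a coordinate $z$ centred at $p$ with $q=dz^2$.

Let $D'$ be the divisor of the $k'$ marked points. Since $H^1(X_q,K^2(D'))=0$, after shrinking $U$ we can choose the following, holomorphically in $q$:

- a Schwarzian equation $y''=Q_0y$ with the prescribed exponents at all $k$ points;
- for each $p$, a quadratic differential $\phi_p$ with principal part $dz^2/z$ at $p$, at most simple poles on $D'$, and no other poles.

For any constants $\nu_p$, the coefficient
$$Q=t^2q+t\sum_p\nu_p\phi_p+Q_0\tag{6.1}$$
has the prescribed exponents.

**Removing the logarithms.** At a point $p$ with exponent $m$, write
$$Q=\frac{m^2-1}{4z^2}+\sum_{j\ge1}r_jz^{j-2}.$$
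A series $z^{(1-m)/2}\sum y_lz^l$ with $y_0=1$ solves the equation if and only if
$$l(l-m)y_l=\sum_{j=1}^lr_jy_{l-j}\qquad(l\ge1).$$
The point is apparent exactly when the equation with $l=m$ holds. This is a polynomial condition $H_m(r_1,\dots,r_m)=0$, weighted homogeneous when $r_j$ has weight $j$.

For (6.1), the quantities $r_j/t^j$ are polynomials in $1/t$. At $1/t=0$ they equal $(\nu_p,1,0,\dots,0)$, truncated to $m$ entries.

Up to a nonzero constant, $H_m(\nu,1,0,\dots,0)$ is the determinant of the $m\times m$ tridiagonal matrix with diagonal $\nu$, subdiagonal $1$, and superdiagonal entries $l(m-l)>0$. This is the characteristic polynomial of a real Jacobi matrix, so its roots are simple. After shrinking $U$, the implicit function theorem gives holomorphic functions $\nu_p(q,1/t)$, defined near $1/t=0$, that make every $p$ apparent.

Let $\mathcal E_{q,t}$ be the flat bundle of the resulting equation, tensored with $\epsilon$. It extends to $S'$, has the same peripheral traces as $\epsilon\rho$, and satisfies (W1).

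**Property (W2).** Choose the smooth identifications of the curves $X_q$ so that they fix the points $p$. Let $d+\upsilon\,dz$ be the local form of the Chern connection of a smooth family of metrics on $K^{-1/2}$. Then
$$Y=\big(y,\;t^{-1}(y'+\upsilon y)\big)$$
is a section of the smooth bundle $K^{-1/2}\oplus K^{1/2}$. The equation $y''=Qy$ becomes
$$dY=\left[t\begin{pmatrix}0&1\\q&0\end{pmatrix}dz+\begin{pmatrix}-\upsilon&0\\\sum\nu_p\phi_p&\upsilon\end{pmatrix}dz+\frac1t\begin{pmatrix}0&0\\(Q_0-\upsilon^2)dz+d\upsilon&0\end{pmatrix}\right]Y.$$
Tensoring with $\epsilon$ does not change this local form. Every smooth $\mathrm{SL}_2(\mathbb C)$-bundle on a surface is trivial, so (W2) holds.

**Conclusion.** By Theorem 3.1, some $\mathcal E_{q,t}$ has monodromy $(\epsilon\rho)\circ\phi$ for a pure mapping class $\phi$ of $S'$. Represent $\phi$ by a homeomorphism that also fixes the points $p$, and change the marking by it. The projective monodromy is then $\bar\rho$.

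The set $U$ and the points $p$ can be chosen so that the pointed curve is arbitrarily close to any given point of $\mathcal M_{g,k}$. This proves the density statement. ∎
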